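\documentclass[a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsmath}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\T{\mathbb{T}}
\def\PP{\mathbb{P}}
\def\one{\mathbf{1}}
\def\ee{\mathbf{e}}
\def\cC{\mathcal{C}}
\def\eps{\varepsilon}
\def\phi{\varphi}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Sk}{Sk}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\numberwithin{equation}{section}

\title[Generalized spectra of random graphs]{Almost all graphs are determined by their generalized spectrum}
\author{Claude}
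\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The inverse problem of recovering a finite graph from one scalar Weyl function is studied for random graphs on $n$ vertices. Two statements are proved, each with failure probability at most $\exp(-n^{1/100})$ for large $n$: (i) A uniformly random graph is determined up to isomorphism by its spectrum together with the spectrum of its complement, and (ii) a random graph of any fixed edge density is determined by its spectrum together with the spectrum of any one of its vertex-deleted subgraphs.
\end{abstract}

\maketitle

\section{Introduction and main results}

Let $\Gamma$ be a simple graph on $n$ vertices with adjacency matrix $A$. The {\em spectrum} of $\Gamma$ is the multiset of eigenvalues of $A$, and the {\em generalized spectrum} is the pair formed by the spectra of $\Gamma$ and of its complement. The purpose of this paper is to prove that almost every graph is determined up to isomorphism by its generalized spectrum. We treat this as an inverse problem for the {\em Weyl function}
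\begin{equation}\label{weyl}
 M(\lambda)=b^\top(A-\lambda)^{-1}b=-\sum_{k\geq0}\frac{b^\top A^kb}{\lambda^{k+1}},\qquad |\lambda|>\|A\|,
\end{equation}
of $A$ with respect to a vector $b$. For $b=\one=(1,\dots,1)^\top$ the number $b^\top A^kb$ counts the walks of length $k$ in $\Gamma$. In this case $M$ can be computed from the generalized spectrum, since the adjacency matrix $\overline A=\one\one^\top-I-A$ of the complement satisfies
\begin{equation}\label{complement}
 \det(-\overline A-1-\lambda)=\det(A-\lambda)\bigl(1-M(\lambda)\bigr).
\end{equation}

The question which graphs are determined by spectral data goes back to the 1950s; see the survey \cite{DH03}. Almost every tree has a cospectral mate \cite{S73}, and Godsil--McKay switching \cite{GM82} produces many nonisomorphic graphs with equal generalized spectra. Haemers conjectured that nevertheless almost all graphs are determined by their spectrum \cite{DH03,H16}, and Koval and Kwan \cite{KK24} showed that at least $e^{cn}$ graphs are. The weaker conjecture for the generalized spectrum has been pursued since the work of Wang and Xu \cite{WX06,WX10}. It is tied to the walk matrix $W=(\one,A\one,\dots,A^{n-1}\one)$, which is invertible for almost all graphs by a theorem of O'Rourke and Touri \cite{OT16}. Wang \cite{W17} proved that the generalized spectrum determines $\Gamma$ if $2^{-\lfloor n/2\rfloor}\det W$ is odd and square-free. Criteria of this kind are expected to hold with a limiting probability strictly between $0$ and $1$; cf. \cite{LW26,W17}. Wang and Zhao \cite{WZ25} excluded, for almost all graphs, those cospectral mates which come from rational orthogonal matrices with a fixed denominator. As far as we know, it has not been shown before that even a positive proportion of graphs is determined by the generalized spectrum.

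A second classical type of data consists of the spectra of $\Gamma$ and of one vertex-deleted subgraph $\Gamma-v$. These correspond to the two spectra in Borg's theorem for Sturm--Liouville operators, and to Gelfand's inverse problem with a boundary consisting of a single point. Uniqueness for graphs with a sufficiently large boundary was shown in \cite{BILL23}, and almost all graphs are known to be determined by walk counts or spectral data collected at all vertices \cite{AFKV24,LS22}. For walk counts from a single vertex, \cite{FKVZ24} contains a result which applies to almost all graphs if Haemers' conjecture and an irreducibility conjecture are true.

We prove unconditional uniqueness theorems for both types of data in the following setting.

\begin{assumption}\label{A1}
The number $\theta\in(0,1)$ is fixed, $n$ is sufficiently large in terms of $\theta$, and $\Gamma$ is a random graph on $\{1,\dots,n\}$ whose edges are present independently with probability $\theta$.
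\end{assumption}

No condition is imposed on the competing graph $\Gamma'$ in the next two theorems. The first one settles the conjecture on the generalized spectrum.

\begin{theorem}\label{generalized}
Let Assumption~\ref{A1} hold with $\theta=1/2$. Then with probability at least $1-\exp(-n^{1/100})$ the following is true. Every graph $\Gamma'$ which has as many walks of length $k$ as $\Gamma$ for $k=0,\dots,2n-1$ is isomorphic to $\Gamma$. In particular, $\Gamma$ is determined by its generalized spectrum.
\end{theorem}

Theorem~\ref{generalized} does not settle Haemers' conjecture for the spectrum alone. It does imply that graphs on $n$ vertices have at least $2^{n^2/4-O(n\log n)}$ different spectra; see Corollary~\ref{count}. The second theorem is a two-spectra theorem, valid at all vertices simultaneously.

\begin{theorem}\label{twospectra}
Let Assumption~\ref{A1} hold. Then with probability at least $1-\exp(-n^{1/100})$ the following is true for every vertex $v$ of $\Gamma$. If $\Gamma'$ is a graph with a vertex $v'$ such that $\Gamma'$ has the spectrum of $\Gamma$ and $\Gamma'-v'$ has the spectrum of $\Gamma-v$, then there is an isomorphism from $\Gamma$ to $\Gamma'$ which maps $v$ to $v'$.
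\end{theorem}

The proofs start from the argument which Behrndt and Rohleder \cite{BR12} used for a Calder\'on problem with partial data. If no eigenvector is invisible from the observation set, then the solutions generated there span the whole space, and equal Weyl functions lead to a unitary equivalence. For graphs this step is known \cite{G12,JN80,WX06} and gives a rational orthogonal matrix $Q$. To show that $Q$ is a permutation matrix we exclude invisible eigenvectors once more, now over all large finite fields at the same time. Only primes which divide a discriminant have to be considered, as in \cite{WY16}. The decisive point for Theorem~\ref{generalized} is to use the discriminant of the Seidel matrix. It is invariant under switching, whereas switching turns $\one$ into an independent random sign vector.

Several tools are adapted from random matrix theory. The idea of fixing a short list of primes before exposing a further column is due to Nguyen and Wood \cite{NW22}. Lemma~\ref{spreadlemma} is a variant, for groups of growing order, of an estimate of Wood \cite{Wo17}; see \cite{FJSS23} for prime fields. Lemma~\ref{nonspread} and Lemma~\ref{dissociated} use ideas from inverse Littlewood--Offord theory \cite{CMMM21,H77,TV09}. Statements similar to Lemma~\ref{lowdegree} and to Step~3 in the proof of Proposition~\ref{invisible} can be found in \cite{OW19} and \cite{OT16,TV17}, respectively. We prove all the versions that are needed here.

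Section~2 contains the proofs. Its two central statements are Proposition~\ref{invisible} on eigenvectors over large fields and Proposition~\ref{moderate} on invariant groups of moderate order. An appendix collects elementary facts on finite abelian groups and quadratic exponential sums.

\section{Proofs of Theorem~\ref{generalized} and Theorem~\ref{twospectra}}

Both theorems will be derived from one statement on pairs $(A,b)$. Throughout, $A$ is the adjacency matrix of a random graph as in Assumption~\ref{A1}. The pair $(A,b)$ is of {\em type I} if $\theta=1/2$ and $b=\one$. It is of {\em type II} if $b$ is independent of $A$ and has independent Bernoulli($\theta$) entries. The {\em Seidel matrix} of the graph is $S=\one\one^\top-I-2A$.

We write $\T=\R/\Z$, $\ee(t)=\exp(2\pi it)$, and $\|t\|$ for the distance from $t\in\T$ to $0$. Over every field $x\cdot y=\sum x_iy_i$, and $x$ is called {\em isotropic} if $x\cdot x=0$. The letter $c$ denotes positive constants which depend only on $\theta$. We fix the parameters
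\begin{equation*}
 h=n^{1/25},\qquad N=e^{h/2},\qquad D=n/h^3,\qquad m=\lfloor n^{1/80}\rfloor,\qquad \delta=1/200,
\end{equation*}
and note that $m^3\log n=o(h)$. With $\theta_*=\max\{\theta,1-\theta\}$ and $\kappa=8\theta(1-\theta)$ we have
\begin{equation}\label{phi}
 \phi(t):=|1-\theta+\theta\ee(t)|\leq1-\kappa\|t\|^2,\qquad t\in\T.
\end{equation}

The denominators of a rational orthogonal matrix will be described by subgroups of $\T^n$ of the following kind.

\begin{definition}\label{admissible}
A finite subgroup $K\subset\T^n$ is {\em admissible} for $(A,b)$ if
\begin{enumerate}
 \item[(a)] $AK\subset K$;
 \item[(b)] $b\cdot x=0$ in $\T$ for all $x\in K$;
 \item[(c)] whenever $a\geq1$ is an integer and $X,Y\in\Z^n$ are such that $X/a$ and $Y/a$ represent elements of $K$, one has $X\cdot Y\equiv0\pmod a$, and, if $a=2$, also $X\cdot X\equiv0\pmod 4$.
\end{enumerate}
\end{definition}

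Every $A$-invariant subgroup of an admissible group is admissible. The first part of the next lemma is the finite-dimensional form of the uniqueness argument in \cite{BR12}.

\begin{lemma}\label{unitary}
Suppose that no real eigenvector of $A$ is orthogonal to $b$. Let $A'\in\Z^{n\times n}$ be symmetric, let $b'\in\Z^n$, and assume that
\begin{equation}\label{moments}
 b\cdot A^kb=b'\cdot (A')^kb',\qquad 0\leq k\leq 2n-1.
\end{equation}
Then there is a rational orthogonal matrix $Q$ with $AQ=QA'$ and $b=Qb'$, and the group $K=(Q\Z^n+\Z^n)/\Z^n$ is admissible.
\end{lemma}

\begin{proof}
Let $W=(b,Ab,\dots,A^{n-1}b)$ and define $W'$ likewise. The orthogonal complement of the range of $W$ is $A$-invariant and contains no eigenvector, so $W$ is invertible. By \eqref{moments},
\begin{equation*}
 W^\top W=(W')^\top W'\quad\text{and}\quad W^\top AW=(W')^\top A'W'.
\end{equation*}
Hence $W'$ is invertible and $Q=W(W')^{-1}$ has the stated properties.

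The lattice $L=Q\Z^n$ is $A$-invariant and contains $b$, and scalar products of its elements are integers. This gives (a) and (b). In the situation of (c) there are $z,z'\in\Z^n$ with $X-az,\,Y-az'\in aL$. Thus $(X-az)\cdot(Y-az')$ and $(X-az)\cdot(X-az)$ are divisible by $a^2$, which implies both congruences.
\end{proof}

In order to count subgroups of $\T^n$ we parametrize them. Let $G$ be a finite abelian group and let $\widehat G$ be the group of its characters $x:G\to\T$. A tuple $g\in G^n$ is {\em generating} if its entries generate $G$. In this case
\begin{equation*}
 K_g=\bigl\{(x(g_1),\dots,x(g_n)):x\in\widehat G\bigr\}
\end{equation*}
is isomorphic to $G$, and each subgroup of $\T^n$ isomorphic to $G$ arises from exactly $|\Aut G|$ generating tuples. By duality,
\begin{equation}\label{invariance}
 AK_g\subset K_g\quad\Longleftrightarrow\quad Ag=(Tg_1,\dots,Tg_n)\ \text{ for some } T\in\End G.
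\end{equation}
For $J\subset\{1,\dots,n\}$ and independent Bernoulli($\theta$) variables $\xi_j$ we set
\begin{equation*}
 \rho_J(g)=\max_{a\in G}\PP\Bigl(\sum_{j\in J}\xi_jg_j=a\Bigr),\qquad \Pi(g)=\max_{w\in G^n}\PP(Ag=w).
\end{equation*}
The quantity $\rho_J(g)$ does not increase when $J$ is enlarged. If one conditions on all edges except those between $J$ and its complement, then the entries $(Ag)_i$, $i\notin J$, become independent. Therefore
\begin{equation}\label{rows}
 \Pi(g)\leq\rho_J(g)^{n-|J|}.
\end{equation}

\begin{definition}
A tuple $g\in G^n$ is {\em spread} if for each nonzero $x\in\widehat G$ there are more than $D$ indices $i$ with $\|x(g_i)\|>\delta$.
\end{definition}

The following three lemmas lead to estimates of $\Pi(g)$ for all generating tuples.

\begin{lemma}\label{sampling}
Let $|G|\leq e^h$, let $R\subset\{1,\dots,n\}$, and let $g_i\in G$ for $i\in R$. Suppose that each nonzero $x\in\widehat G$ satisfies $\|x(g_i)\|>\delta$ for at least $D/2$ indices $i\in R$. Then there is $J\subset R$ with $|J|\leq h^5$ such that
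\begin{equation*}
 \Bigl|\,|G|\,\PP\Bigl(\sum_{j\in J}\xi_jg_j=a\Bigr)-1\Bigr|\leq e^{-h},\qquad a\in G.
\end{equation*}
In particular, each element of $G$ is a subset sum of $(g_j)_{j\in J}$.
\end{lemma}

\begin{proof}
By Fourier inversion the left hand side is at most $\sum_{x\neq0}\prod_{j\in J}\phi(x(g_j))$. Put each $i\in R$ into $J$ independently with probability $s=h^5/(4n)$. By \eqref{phi} the expectation of this sum is at most
\begin{equation*}
 e^h(1-s\kappa\delta^2)^{D/2}\leq\exp(h-\kappa\delta^2h^2/8)\leq e^{-h}/4,
\end{equation*}
and the expectation of $|J|$ is at most $h^5/4$. Markov's inequality shows that a suitable $J$ exists.
\end{proof}

\begin{lemma}\label{nonspread}
Let $|G|\leq e^h$. The sum of $\Pi(g)$ over all generating tuples $g\in G^n$ which are not spread is at most $e^{-cn}$.
\end{lemma}

\begin{proof}
For each such $g$ we construct a set $J$ with $|J|\leq4n/h^2$ and a set $B\subset G$ such that
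\begin{equation}\label{container}
 g_i\in B\ \text{ for all } i\notin J,\qquad |B|\,\rho_J(g)\leq\frac{1+\theta_*}2.
\end{equation}
The set $B$ will either be a subgroup or be determined by $J$, $(g_j)_{j\in J}$ and one character. This suffices. Indeed, there are at most $(1+n|G|)^{4n/h^2}e^{O(h^2)}=e^{o(n)}$ possibilities for $J$, $(g_j)_{j\in J}$ and $B$. By \eqref{rows} and \eqref{container} each of them contributes at most $((1+\theta_*)/2)^{n/2}$ to the sum.

{\bf Step 1.} Start with $J_0=\emptyset$, and always let $G_0$ be the subgroup generated by the $g_i$ with $i\notin J_0$. If some $x\in\widehat G$ is nonzero on $G_0$ but $x(g_i)\neq0$ holds for at most $2D$ indices $i\notin J_0$, add these indices to $J_0$. This replaces $G_0$ by a proper subgroup, so it can happen at most $\log_2|G|$ times. At the end $|J_0|\leq3n/h^2$, and
\begin{equation}\label{robust}
 \#\{i\notin J_0:x(g_i)\neq0\}>2D\quad\text{for all } x\in\widehat G \text{ with } x|_{G_0}\neq0.
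\end{equation}

{\bf Step 2.} Suppose first that each $x$ with $x|_{G_0}\neq0$ satisfies $\|x(g_i)\|>\delta$ for more than $D$ indices $i\notin J_0$. Then $G_0\neq G$, because $g$ is not spread. Hence $g_j\notin G_0$ for some $j\in J_0$, and $\sum_{j\in J_0}\xi_jg_j$ lies in any given coset of $G_0$ with probability at most $\theta_*$. Apply Lemma~\ref{sampling} to $G_0$ and the complement of $J_0$, and let $J$ be the union of $J_0$ with the resulting set. Then $\rho_J(g)\leq\theta_*(1+e^{-h})/|G_0|$, and \eqref{container} holds with $B=G_0$.

{\bf Step 3.} In the remaining case there is $x_0\in\widehat G$ with $x_0|_{G_0}\neq0$ such that $\|x_0(g_i)\|>\delta$ for at most $D$ indices $i\notin J_0$. Initially let $J$ consist of $J_0$ and these indices. Define
\begin{equation*}
 w(x)=\prod_{j\in J}\phi(x(g_j)),\qquad Z=\sum_{x\in\widehat G}w(x),\qquad
 \nu(a)=\Bigl(\frac1Z\sum_{x\in\widehat G}w(x)\|x(a)\|^2\Bigr)^{1/2}.
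\end{equation*}
Then $1\leq Z\leq e^h$, the function $\nu$ is even and subadditive on $G$, and $\rho_J(g)\leq Z/|G|$ by Fourier inversion. As long as there is $i\notin J$ with $\nu(g_i)>\delta$, add $i$ to $J$ and update $w$, $Z$ and $\nu$. By \eqref{phi} each addition multiplies $Z$ by at most $1-\kappa\delta^2$. So the process stops after at most $h/(\kappa\delta^2)\leq D$ additions. Now
\begin{equation*}
 B=\bigl\{a\in G:\nu(a)\leq\delta,\ \|x_0(a)\|\leq\delta\bigr\}
\end{equation*}
contains all $g_i$ with $i\notin J$. Since $|J\setminus J_0|\leq2D$, it follows from \eqref{robust} that $\eta=\max_{a\in B}\|x_0(a)\|$ is positive. Choose $a_*\in B$ with $x_0(a_*)=\eta$ in $\T$.

The eight sets $B+3ja_*$, $0\leq j\leq7$, are disjoint, since $x_0$ maps them into the disjoint arcs $[(3j-1)\eta,(3j+1)\eta]$. On these sets $\nu\leq22\delta$, and hence
\begin{equation*}
 F(a):=\sum_{x\in\widehat G}w(x)\ee(x(a))\geq Z\bigl(1-2\pi^2\nu(a)^2\bigr)\geq Z/2;
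\end{equation*}
here $F$ is real because $w$ is even. Parseval's identity gives $\sum_aF(a)^2=|G|\sum_xw(x)^2\leq|G|Z$. Consequently $8|B|\leq4|G|/Z$. Thus $|B|\rho_J(g)\leq1/2$, and \eqref{container} holds.
\end{proof}

Let $\Sk(G)$ be the group of biadditive maps $\beta:G\times G\to\T$ with $\beta(a,a')=-\beta(a',a)$.

\begin{lemma}\label{spreadlemma}
Let $|G|\leq e^h$ and let $g\in G^n$ be spread. Then $\Pi(g)\leq2\,|\Sk(G)|\,|G|^{-n}$.
\end{lemma}

\begin{proof}
For $y\in\widehat G^n$ put $\gamma_{ij}=y_i(g_j)+y_j(g_i)$. Fourier inversion on $G^n$ yields
\begin{equation}\label{fourier}
 |G|^n\,\Pi(g)\leq\sum_{y\in\widehat G^n}\prod_{i<j}\phi(\gamma_{ij}).
\end{equation}
Given $y$, call an index $i$ {\em heavy} if $\|\gamma_{ij}\|>\delta/(3h^5)$ for more than $D/(10h^5)$ indices $j\neq i$, and {\em light} otherwise. If there are $s$ heavy indices, then by \eqref{phi} the product in \eqref{fourier} is at most $\exp(-csD/h^{15})=\exp(-csh^7)$.

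Assume that $s\leq D/2$. We claim that there is $\beta\in\Sk(G)$ with $y_i=\beta(g_i,\cdot)$ for all light $i$. To see this, let $r\in\Z^n$ be supported on light indices, with $\sum|r_i|\leq3h^5$. Then
\begin{equation}\label{relations}
 \sum_ir_ig_i=0\quad\Longrightarrow\quad\sum_ir_iy_i=0.
\end{equation}
In fact, the character $x=\sum r_iy_i$ satisfies $x(g_j)=\sum_ir_i\gamma_{ij}$. Hence $\|x(g_j)\|\leq\delta$ for all but at most $3h^5+3D/10\leq D$ indices $j$, and $x=0$ as $g$ is spread.

Lemma~\ref{sampling}, applied to the light indices, shows that each $a\in G$ can be written as $\sum_{j\in J_a}g_j$ with a set $J_a$ of at most $h^5$ light indices. Put $\beta(a,\cdot)=\sum_{j\in J_a}y_j$. By \eqref{relations} the map $\beta$ is biadditive and $\beta(g_i,\cdot)=y_i$ for all light $i$. For light $i$ the character $\beta(g_i,\cdot)+\beta(\cdot,g_i)$ takes the value $\gamma_{ij}$ at $g_j$ whenever $j$ is light. Its value at $g_j$ therefore has norm at most $\delta$, apart from at most $D/2+1+D/(10h^5)\leq D$ indices $j$, and so it vanishes. The $g_i$ with light $i$ generate $G$, and the claim follows.

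Thus for $s\leq D/2$ at most $|\Sk(G)|(n|G|)^s$ tuples $y$ have $s$ heavy indices. For $s>D/2$ we bound the number of tuples by $|G|^n$. Then the right hand side of \eqref{fourier} is at most
\begin{equation*}
 |\Sk(G)|\sum_{s\geq0}\bigl(ne^{h-ch^7}\bigr)^s+e^{nh-cnh^4/2}\leq2\,|\Sk(G)|.\qedhere
\end{equation*}
\end{proof}

As a first application we exclude eigenvalues of small algebraic degree. An integer matrix will be called {\em good} if its characteristic polynomial has no factor over $\Q$ of degree between $1$ and $m$.

\begin{lemma}\label{lowdegree}
Let $n/5\leq k\leq n$, and let $H$ be the adjacency matrix or the Seidel matrix of a random graph on $k$ vertices with edge probability $\theta$. Then $H$ is good with probability at least $1-4n^{-m^2}$.
\end{lemma}

\begin{proof}
The eigenvalues of $H$ lie in $[-n,n]$. A monic factor of degree at most $m$ thus has integer coefficients bounded by $(2n)^m$, which leaves at most $n^{2m^2}$ candidates. Fix a candidate $f$, a prime $\ell$ between $n^{3m^2}$ and $2n^{3m^2}$, and a root $\lambda\in\overline\F_\ell$ of $f$. Let $G$ be the additive group of $\F_\ell(\lambda)$. Since $\log|G|=o(h)$, Lemma~\ref{nonspread} and Lemma~\ref{spreadlemma} apply with $k$ in place of $n$.

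If $f$ divides the characteristic polynomial, then $Hg=\lambda g$ has at least $\ell-1$ nonzero solutions $g\in G^k$. Each of them is generating, since the additive span of its entries is invariant under multiplication by $\lambda$. As $H$ is symmetric with zero diagonal, each of them satisfies
\begin{equation}\label{compatible}
 \sum_i\beta(g_i,\lambda g_i)=\sum_{i,j}H_{ij}\beta(g_i,g_j)=0,\qquad\beta\in\Sk(G).
\end{equation}
Suppose that $\beta(a,\lambda a)=0$ for all $a$. Polarization gives $\beta(a,\lambda a')=\beta(\lambda a,a')$, and hence $\beta(a,a')=\beta(1,aa')$. So $\beta$ is both symmetric and skew, and $\beta=0$ as $\ell$ is odd. Now \eqref{quadcount} in the Appendix, with the dual group of $\Sk(G)$ as target, shows that the proportion of $g\in G^k$ with $\sum_i\beta(g_i,\lambda g_i)=0$ for all $\beta$ is at most $|\Sk(G)|^{-1}+2^{-k/2}$.

For both choices of $H$ we have $\PP(Hg=\lambda g)\leq\Pi(g)$, again because $\ell$ is odd. In view of \eqref{compatible} the expected number of nonzero solutions is at most
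\begin{equation*}
 e^{-ck}+2\,|\Sk(G)|\bigl(|\Sk(G)|^{-1}+2^{-k/2}\bigr)\leq3.
\end{equation*}
Thus $f$ is a factor with probability at most $3/(\ell-1)$, and it remains to sum over $f$.
\end{proof}

The next lemma is deterministic and holds for all primes at once.

\begin{lemma}\label{dissociated}
Let $k\leq n$ and let $H$ be a good $k\times k$ matrix with entries in $\{0,\pm1\}$. Let $x$ be an eigenvector of $H$ with eigenvalue $\lambda$, either over $\R$, or over $\overline\F_p$ with $|\F_p(\lambda)|>N$. Then $x$ has $m$ coordinates whose $2^m$ subset sums are distinct.
\end{lemma}

\begin{proof}
Choose a maximal set $J$ of indices such that $y=(x_j)_{j\in J}$ has distinct subset sums, and suppose that $r=|J|<m$. By maximality $x=Ey$ for a $k\times r$ matrix $E$ with entries in $\{0,\pm1\}$ whose rows indexed by $J$ form the identity matrix. In particular, $y\neq0$. Let $P$ consist of the rows of $HE$ indexed by $J$, and let $F=HE-EP$. These are integer matrices, and $Hx=\lambda x$ implies
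\begin{equation}\label{reduced}
 Py=\lambda y,\qquad Fy=0.
\end{equation}
Hence $\lambda$ has degree at most $r$ over the prime field. In the real case this contradicts the assumption that $H$ is good.

In characteristic $p$ let $\mathcal O$ be the integer matrix obtained by stacking $F,FP,\dots,FP^{r-1}$, and let $V\subset\Q^r$ be its kernel. Then $PV\subset V$ and $HE=EP$ on $V$. So $EV$ is a rational $H$-invariant subspace of dimension $\dim V<m$, and $V=0$ since $H$ is good. Thus $\mathcal O$ has a nonzero $r\times r$ minor. This minor is divisible by $p$, because $\mathcal Oy=0$ by \eqref{reduced}. The entries of $P$, $F$ and $\mathcal O$ are bounded by $n$, $n^2$ and $n^{2r}$, respectively. It follows that $p\leq r!\,n^{2r^2}\leq n^{3m^2}$ and $|\F_p(\lambda)|\leq n^{3m^3}\leq N$, a contradiction.
\end{proof}

The following proposition plays the role which unique continuation plays in \cite{BR12}.

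\begin{proposition}\label{invisible}
Let $(A,b)$ be of type I or II. Then the following statements hold with probability at least $1-e^{-cm}$.
\begin{enumerate}
 \item[(i)] No real eigenvector of $A$ is orthogonal to $b$.
 \item[(ii)] Let $p$ be any prime, odd in the case of type I, and let $\lambda\in\overline\F_p$ with $|\F_p(\lambda)|>N$. Then there is no nonzero $x\in\overline\F_p^{\,n}$ with $Ax=\lambda x$, $b\cdot x=0$ and $x\cdot x=0$.
\end{enumerate}
\end{proposition}

\begin{proof}
We first make the vector independent of the matrix. Then we expose the matrix column by column and test each column against a short list of eigenvectors. For type I only odd primes are considered throughout the proof.

{\bf Step 1.} Take a random graph on $n+1$ vertices with edge probability $\theta$. Let $H$ be its Seidel matrix for type I and its adjacency matrix for type II. Write the leading principal submatrices of $H$ as
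\begin{equation*}
 H_{k+1}=\begin{pmatrix}H_k&u_k\\u_k^\top&0\end{pmatrix},
\end{equation*}
so that $u_k$ is independent of $H_k$. It suffices to prove (i) and (ii) for $(H_n,u_n)$. For type II this pair has the distribution of $(A,b)$. For type I let $\Delta=\diag(u_n)$. Then $\Delta H_n\Delta$ is the Seidel matrix of a uniformly random graph, and we may assume that
\begin{equation*}
 \Delta H_n\Delta=\one\one^\top-I-2A.
\end{equation*}
If $Ax=\lambda x$ and $\one\cdot x=0$, then $x'=\Delta x$ satisfies
\begin{equation*}
 H_nx'=(-1-2\lambda)x',\qquad u_n\cdot x'=0,\qquad x'\cdot x'=x\cdot x.
\end{equation*}
Moreover, $\F_p(-1-2\lambda)=\F_p(\lambda)$ for odd $p$.

{\bf Step 2.} Let $n/5\leq k\leq n$. The {\em test values} of $H_k$ are its real eigenvalues and, if the discriminant of its characteristic polynomial is nonzero, also its eigenvalues $\lambda\in\overline\F_p$ such that $p$ divides the discriminant and $|\F_p(\lambda)|>N$. For each test value choose one eigenvector. If the eigenspace contains at most two isotropic lines, choose in addition a nonzero vector on each of them. These {\em test vectors} are selected by a rule which depends only on $H_k$.

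The discriminant has modulus at most $(2n)^{n^2}$. If it is nonzero, it has at most $n^2\log_2(2n)$ prime divisors. So there are at most $n^4$ test vectors. If $H_k$ is good, then by Lemma~\ref{dissociated} each of them is orthogonal to $u_k$ with conditional probability at most $\theta_*^m$. Together with Lemma~\ref{lowdegree} this shows that, outside an event of probability at most $4n^{1-m^2}+n^5\theta_*^m\leq e^{-cm}$,
\begin{equation}\label{tests}
 u_k\cdot x\neq0\quad\text{for all test vectors } x \text{ of } H_k \text{ and all } n/5\leq k\leq n.
\end{equation}
We assume \eqref{tests} from now on. Let $\lambda$ be a test value of $H_k$ and let $(y,t)\in\ker(H_{k+1}-\lambda)$. Then $(H_k-\lambda)y+tu_k=0$, and scalar multiplication by a test vector gives $t=0$. Hence $\ker(H_{k+1}-\lambda)$ is isomorphic to $\ker(H_k-\lambda)\cap u_k^\perp$, and
\begin{equation}\label{drop}
 \dim\ker(H_k-\lambda)=\dim\ker(H_{k+1}-\lambda)+1.
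\end{equation}

{\bf Step 3.} Let $\lfloor n/2\rfloor\leq k\leq n$ and suppose that $H_k$ has a multiple real eigenvalue $\lambda$. By interlacing, $\lambda$ is an eigenvalue of $H_{k-1}$, and by \eqref{drop} its multiplicity there is larger by one. Repeating this, we find that its multiplicity for $H_j$, $j=\lfloor k/2\rfloor$, is at least $2+k-j>j$, which is impossible. So for these $k$ the matrix $H_k$ has simple eigenvalues and nonzero discriminant. In particular, each real eigenvector of $H_n$ is a multiple of a test vector, and (i) follows.

{\bf Step 4.} Let $|\F_p(\lambda)|>N$ and $\lfloor n/2\rfloor\leq k\leq n$, and suppose that
\begin{equation}\label{bad}
 \ker(H_k-\lambda)\ \text{ contains an isotropic vector } x\neq0 \text{ with } u_k\cdot x=0.
\end{equation}
The subspaces $\overline\F_px\subset x^\perp$ are $H_k$-invariant, and $H_k$ acts as $\lambda$ on both $\overline\F_px$ and $\overline\F_p^{\,k}/x^\perp$. Thus $\lambda$ is a multiple root of the characteristic polynomial modulo $p$. By Step~3 it is therefore a test value of $H_k$.

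By \eqref{tests} the eigenspace contains more than two isotropic lines. So it has dimension at least three, or it is a plane consisting of isotropic vectors. Since $\overline\F_p$ is algebraically closed, in both cases it contains a nonzero isotropic vector of the form $(y,0)$. Then $H_{k-1}y=\lambda y$ and $u_{k-1}\cdot y=0$, that is, \eqref{bad} holds for $k-1$.

If (ii) failed, $\lambda$ would consequently be a test value of $H_k$ for all $\lfloor n/2\rfloor\leq k\leq n$. By \eqref{drop} the kernel of $H_{\lfloor n/2\rfloor}-\lambda$ would have dimension greater than $n/2$, which is impossible. This proves (ii).
\end{proof}

For type I the prime $2$ requires a separate argument. A {\em doubly even code} is a subspace $\cC\subset\F_2^n$ in which the number of nonzero coordinates of each vector, its weight, is divisible by $4$. Such a code satisfies $\cC\subset\cC^\perp$, and hence $\dim\cC\leq n/2$.

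\begin{lemma}\label{two}
Let $\theta=1/2$. The expected number of $A$-invariant doubly even codes of dimension $k$ is $O(2^{-k})$, uniformly in $n$ and $k$.
\end{lemma}

\begin{proof}
Let $1\leq k\leq n/2$ and $d_k=2^{kn-3k(k+1)/2}$. We first count the ordered bases of doubly even codes which do not contain $\one$. If the first $j$ vectors span $\cC_j$, then the next one lies in the space $U=(\cC_j+\F_2\one)^\perp$ of dimension $n-1-j$. It is a zero of the quadratic form on $U$ given by half the weight modulo $2$. The associated bilinear form is $x\cdot y$, and its radical $U\cap U^\perp$ has at most $2^{j+1}$ elements. By \eqref{gauss} the number of zeros is at most $2^{n-2-j}(1+2^{j+1-n/2})$. We multiply over $0\leq j<k$ and divide by $|\mathrm{GL}_k(\F_2)|\geq2^{k^2-2}$, and obtain $O(d_k)$ codes.

A code of dimension $k$ which contains $\one$ has $2^{k-1}$ hyperplanes not containing $\one$, and each of them determines it. As $d_k/d_{k-1}=2^{n-3k}\geq2^{-k}$, there are $O(d_k)$ of these codes as well.

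Modulo $2$ the matrix $A$ defines a uniformly random alternating form, and $A\cC\subset\cC$ means that this form vanishes on $\cC\times\cC^\perp$. In a basis adapted to $\cC\subset\cC^\perp$ these are $\binom k2+k(n-2k)$ independent linear conditions. They hold with probability $2^{-k}/d_k$.
\end{proof}

For a finite abelian group $G$ let $\tau(G)=\#\{a\in G:2a=0\}$.

\begin{proposition}\label{moderate}
Let $(A,b)$ be of type I or II. Then the following statements hold with probability at least $1-e^{-ch}$.
\begin{enumerate}
 \item[(i)] If $K\subset\T^n$ is an $A$-invariant subgroup with $|K|\leq N^2$, then each nonzero $x\in K$ has more than $D$ coordinates with $\|x_i\|>\delta$.
 \item[(ii)] For type I, each admissible group $K$ satisfies $\tau(K)\leq N^{1/8}$.
 \item[(iii)] There is no admissible group $K$ with $N<|K|\leq N^2$.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Up to isomorphism there are $e^{O(h^2)}$ pairs $(G,T)$ with $|G|\leq N^2=e^h$ and $T\in\End G$. By \eqref{invariance} and Lemma~\ref{nonspread}, the probability that some $K_g$ of order at most $N^2$ is invariant although $g$ is not spread is at most $e^{O(h^2)-cn}$.

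(ii) If $K$ is admissible, then $\{x\in K:2x=0\}$, regarded as a subspace of $\F_2^n$, is an $A$-invariant doubly even code. By Lemma~\ref{two} statement (ii) fails with probability $O(N^{-1/8})$.

(iii) Fix $G=\bigoplus_{k=1}^r\Z/a_k\Z$ with $1<a_1\mid a_2\mid\dots\mid a_r$ and $|G|\leq N^2$. Put $\tau=\tau(G)$, $\alpha=\prod_{k<l}a_k$ and $\eps(G)=|\End G|/|\Aut G|$. Then $|\Sk(G)|=\tau\alpha$; see the Appendix. Consider the quadratic map
\begin{equation*}
 \Theta:G\to\bigoplus_{k\leq l}\Z/a_k\Z,\qquad\Theta(z)=(z_kz_l)_{k\leq l},
\end{equation*}
whose target has order $\alpha|G|$. Suppose that $K_g$ is admissible, and let $X_k\in\Z^n$ represent the $k$-th components of $g_1,\dots,g_n$. Then $X_k/a_k\in K_g$. For $k\leq l$, condition (c) of Definition~\ref{admissible} with $a=a_l$ gives $X_k\cdot X_l\equiv0\pmod{a_k}$. Together with condition (b) this means that
\begin{equation}\label{constraints}
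 \sum_i\Theta(g_i)=0,\qquad\sum_ib_ig_i=0.
\end{equation}

For type I we apply \eqref{quadcount} to the map $z\mapsto(\Theta(z),z)$. A character of the target, composed with this map, has the form
\begin{equation*}
 z\mapsto\sum_{k\leq l}\frac{s_{kl}z_kz_l}{a_k}+\sum_k\frac{t_kz_k}{a_k},\qquad s_{kl},t_k\in\Z/a_k\Z.
\end{equation*}
Suppose that this function vanishes. Evaluating it at $\pm e_k$ and $e_k+e_l$, where the $e_k$ are the standard generators, we get $s_{kk}=t_k=-t_k$ and $s_{kl}=0$ for $k<l$. There are at most $\tau$ such characters. Since $\alpha|G|^2=e^{O(h^2)}\leq2^{n/2}$, the proportion of $g\in G^n$ which satisfy \eqref{constraints} is at most $2\tau/(\alpha|G|^2)$.

For type II the same computation with $t_k=0$ shows that the first equation in \eqref{constraints} holds for a proportion at most $2/(\alpha|G|)$. If $g$ is spread, then by Lemma~\ref{sampling} the second one holds with probability at most $2/|G|$, independently of $A$.

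By \eqref{invariance} and Lemma~\ref{spreadlemma}, for spread $g$ the group $K_g$ is $A$-invariant with probability at most $2\tau\alpha\,|\End G|\,|G|^{-n}$. Recall that each group is represented by $|\Aut G|$ tuples. The expected number of admissible groups $K_g$ with spread $g\in G^n$ is therefore at most
\begin{equation*}
 \frac{4\eps(G)\tau^2}{|G|^2}\quad\text{for type I},\qquad\frac{8\eps(G)\tau}{|G|^2}\quad\text{for type II}.
\end{equation*}
It follows that the event in which (i) and (ii) hold and (iii) fails has probability at most
\begin{equation*}
 8N^{1/8}\sum_{|G|>N}\frac{\eps(G)\tau(G)}{|G|^2}\leq8N^{-1/8}\sum_G\frac{\eps(G)\tau(G)}{|G|^{7/4}},
\end{equation*}
where the sums run over isomorphism types. The last series converges by \eqref{series}.
\end{proof}

The two propositions together force the matrix $Q$ from Lemma~\ref{unitary} to be integral.

\begin{proposition}\label{rigid}
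Let $(A,b)$ be of type I or II. With probability at least $1-e^{-cm}$ the following holds. If a symmetric matrix $A'\in\{0,1\}^{n\times n}$ and a vector $b'\in\{0,1\}^n$ satisfy \eqref{moments}, then $A'=P^\top AP$ and $b'=P^\top b$ for a permutation matrix $P$.
\end{proposition}

\begin{proof}
Assume the conclusions of Proposition~\ref{invisible} and Proposition~\ref{moderate}, which do not involve $(A',b')$. By Proposition~\ref{invisible}~(i) we can apply Lemma~\ref{unitary} and obtain $Q$ and an admissible group $K$. We regard $K$ as a finite $\Z[t]$-module on which $t$ acts as $A$.

Suppose that $K$ has a composition factor of order greater than $N$. Then $K$ has a simple submodule $K_0$ of the same order; see the Appendix. It is annihilated by a prime $p$, and for type I this prime is odd by Proposition~\ref{moderate}~(ii). Regard $K_0$ as a subspace of $\F_p^n$. By admissibility it is orthogonal to itself and to $b$, and by simplicity $A$ acts on it with an irreducible characteristic polynomial. Over $\overline\F_p$ we thus find an isotropic eigenvector which is orthogonal to $b$ and whose eigenvalue satisfies $|\F_p(\lambda)|=|K_0|>N$. This contradicts Proposition~\ref{invisible}~(ii).

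Hence all composition factors have order at most $N$. If $|K|>N$, then some member of a composition series has order in $(N,N^2]$, contrary to Proposition~\ref{moderate}~(iii). So $|K|\leq N$. By Proposition~\ref{moderate}~(i), every vector in $\R^n$ which represents a nonzero element of $K$ has squared Euclidean length greater than $D\delta^2>1$. The columns of $Q$ are unit vectors and represent elements of $K$. Therefore they lie in $\Z^n$, and $Q$ is a signed permutation matrix. Taking absolute values of the entries in $A'=Q^\top AQ$ and $b'=Q^\top b$ gives the assertion.
\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{generalized}}]
The number of walks of length $0$ is the number of vertices. So the adjacency matrix $A'$ of $\Gamma'$ has size $n$, and \eqref{moments} holds with $b=b'=\one$. The first assertion follows from Proposition~\ref{rigid} for type I, since $e^{-cm}\leq\exp(-n^{1/100})$. If $\Gamma'$ has the generalized spectrum of $\Gamma$, then the two Weyl functions agree by \eqref{complement}, and the numbers of walks agree by \eqref{weyl}.
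\end{proof}

\begin{proof}[{\bf Proof of Theorem~\ref{twospectra}}]
For convenience let $\Gamma$ have $n+1$ vertices. Fix a vertex $v$, let $A$ be the adjacency matrix of $\Gamma-v$, and let $b$ be the indicator vector of the neighbours of $v$. Then $(A,b)$ is of type II, and the adjacency matrix $A_\Gamma$ of $\Gamma$ satisfies
\begin{equation}\label{schur}
 \det(A_\Gamma-\lambda)=-\det(A-\lambda)\bigl(\lambda+M(\lambda)\bigr).
\end{equation}
The same formula holds for the pair $(A',b')$ associated with $\Gamma'$ and $v'$. The assumptions on the spectra thus imply that the Weyl functions agree, which gives \eqref{moments}. The permutation from Proposition~\ref{rigid}, extended by $v\mapsto v'$, is the required isomorphism. Summing over $v$ bounds the failure probability by $(n+1)e^{-cm}\leq\exp(-(n+1)^{1/100})$.
\end{proof}

\begin{corollary}\label{count}
The number of different spectra of graphs on $n$ vertices is at least
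\begin{equation*}
 (1-o(1))\Bigl(2^{\binom n2}/n!\Bigr)^{1/2}=2^{n^2/4-O(n\log n)}.
\end{equation*}
\end{corollary}

\begin{proof}
By Theorem~\ref{generalized} there are at least $(1-o(1))2^{\binom n2}/n!$ different generalized spectra, and each of them is a pair of spectra.
\end{proof}

\begin{remark}
The proofs use nothing but the Weyl function, so other data which determine it can be substituted. For real $y$ and $b=\one$ one has $\det(A+y\one\one^\top-\lambda)=\det(A-\lambda)(1+yM(\lambda))$, which is of the form $f_0+yf_1$ with integer polynomials $f_0,f_1$. Hence for irrational $y$ almost all graphs are determined by the spectrum of the single matrix $A+y\one\one^\top$. Similarly, by \eqref{schur} the diagonal entry of $(A_\Gamma-\lambda)^{-1}$ at $v$ equals $-(\lambda+M(\lambda))^{-1}$. So in Theorem~\ref{twospectra} the two spectra may be replaced by the number of vertices and the numbers of closed walks of each length at $v$.
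\end{remark}

\section*{Appendix}
\setcounter{equation}{0}
\renewcommand{\theequation}{A.\arabic{equation}}

We collect the elementary algebraic facts which were used above.

\subsection*{Finite abelian groups and modules}
Let $G=\bigoplus_{k=1}^r\Z/a_k\Z$ with $1<a_1\mid\dots\mid a_r$ and standard generators $e_k$. A form $\beta\in\Sk(G)$ is specified by the values $\beta(e_k,e_l)\in a_k^{-1}\Z/\Z$, $k\leq l$, subject only to $2\beta(e_k,e_k)=0$. Hence $|\Sk(G)|=\tau(G)\prod_{k<l}a_k$. Every subgroup of $G$ is generated by at most $\log_2|G|$ elements. For $|G|\leq e^h$ the numbers of subgroups, endomorphisms and biadditive forms are therefore $e^{O(h^2)}$, and so is the number of isomorphism types of such groups.

Let $G$ have order $p^k$, and suppose that its cyclic factors have $s$ different orders, with multiplicities $r_1,\dots,r_s$. Then $s\leq\sqrt{2k}$. The quotient of the ring $\End G$ by its radical is the product of the matrix rings $\F_p^{r_j\times r_j}$, and in each of them at least a quarter of the elements are invertible. Thus $\eps(G)=|\End G|/|\Aut G|\leq4^s$. There are at most $e^{3\sqrt k}$ partitions of $k$, so the sum of $\eps(G)$ over all types of order $p^k$ is at most $e^{5\sqrt k}$. Since $\eps$ and $\tau$ are multiplicative over primary components,
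\begin{equation}\label{series}
 \sum_G\frac{\eps(G)\tau(G)}{|G|^{7/4}}\leq\Bigl(\sum_{k\geq0}e^{5\sqrt k}2^{-3k/4}\Bigr)\prod_{p\text{ odd}}\Bigl(\sum_{k\geq0}e^{5\sqrt k}p^{-7k/4}\Bigr)<\infty.
\end{equation}

A $\Z[t]$-module of finite order is the direct sum of its primary components. The component belonging to a maximal ideal $\mathfrak m$ has only the composition factor $\Z[t]/\mathfrak m$. Hence each composition factor is isomorphic to a submodule.

\subsection*{Quadratic exponential sums}
A map $\Theta:G\to G'$ between abelian groups is {\em quadratic} if $\Theta(a+a')-\Theta(a)-\Theta(a')$ is biadditive. Let $G$ be finite, let $q:G\to\T$ be quadratic, and let $R$ be the radical of the associated biadditive form. Expanding the square gives
\begin{equation}\label{gauss}
 \Bigl|\sum_{a\in G}\ee(q(a))\Bigr|^2=|G|\sum_{a\in R}\ee(q(a))\leq|G|\,|R|.
\end{equation}
If $q\neq0$, then either $R\neq G$ or $q$ is a nonzero character. In both cases the mean of $\ee(q)$ over $G$ has modulus at most $2^{-1/2}$. For a quadratic map $\Theta$ into a finite group $G'$, Fourier inversion on $G'$ therefore yields
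\begin{equation}\label{quadcount}
 \frac{\#\{g\in G^n:\sum_i\Theta(g_i)=0\}}{|G|^n}\leq\frac{\#\{x\in\widehat{G'}:x\circ\Theta=0\}}{|G'|}+2^{-n/2}.
\end{equation}

\end{document}
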